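# Minimax Estimation and Triangulation with Boundary and Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the reconstruction of a $d$-dimensional $\mathcal C^2$ submanifold $M\subset\mathbb R^D$ with boundary from noisy data. From any finite set within Hausdorff distance $\varepsilon$ of $M$, we compute a triangulated manifold that is ambient isotopic to $M$ and $O(\varepsilon)$-close to it, boundary included. This holds in every dimension and codimension. We then consider $n$ points drawn from a $\beta$-Hölder density on $M$ and blurred by Gaussian noise of small level $\sigma$. For $d\ge2$, the minimax rate for both $M$ and $\partial M$ is
$$(\log n/n)^{2/(d+1)}+(\sigma\log n/n)^{2/(d+3)}+(\sigma/L^{3/2})^{1+\beta},$$
where $L$ is an explicit logarithm. The bounds match up to constants for $\beta<1$, and up to logarithms for $\beta=1$. The upper bound is attained by a topologically exact triangulation computed in time $O(Dn^4)$, with constants that do not depend on $D$.

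## 1 Introduction

A basic task of geometric inference is to recover a $d$-dimensional submanifold $M\subset\mathbb R^D$ from points sampled near it. The estimate should be close to $M$, have the topology of $M$, and be computable when $D\gg d$. Much is known about these three requirements for closed manifolds. This paper treats them together when $M$ has a boundary and the data are noisy.

### 1.1 Support estimation with boundary

#### Overview

Aamari, Aaron and Levrard [1] gave the first minimax analysis of manifolds with boundary. From $n$ exact samples they estimate $M$ and $\partial M$ within $(\log n/n)^{2/(d+1)}$, which they show to be optimal up to the logarithm. Their concluding section raises the following two problems, among others.

(i) *Topology.* Their estimator of $M$ is a union of flat patches. Closed manifolds can be triangulated from samples, with the right isotopy type and at the optimal rate [6, 2]. Can this be done when $\partial M\ne\emptyset$?

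(ii) *Noise.* Their method only tolerates noise smaller than the target accuracy. For closed manifolds, Gaussian noise of level $\sigma$ can be averaged out to an error of about $\sigma^2$, using a number of samples polynomial in $1/\sigma$ [14, 22, 19]. Is such denoising possible at a boundary?

#### Background

The homotopy type of a set of positive reach can be recovered from a sample [3], but it does not distinguish a disc from a point, or an annulus from a Möbius strip. To our knowledge, isotopic reconstruction with boundary was available in two cases: surfaces in $\mathbb R^3$ [11], and level sets of a given map cut by a given function [7]. The bi-Lipschitz triangulations of [8] allow a boundary, but the manifold must be known.

Under Gaussian noise of fixed size, the known rates are logarithmic. See [15] for manifolds, [9] for convex bodies and [16] for the endpoint of an interval. Hall and Simar [18] showed that small noise causes a bias of order $\sigma^2$ only, when one locates the edge of a smooth density in dimension one or two. We know of no earlier minimax rate for a boundary as a joint function of $n$ and $\sigma$.

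### 1.2 Contribution

Theorem 3.1 solves problem (i). It turns any Hausdorff approximation of $M$ into an ambient isotopic triangulation, at the cost of a constant factor in accuracy and in time linear in $D$.

Theorems 3.2 and 3.3 answer problem (ii). Suppose that the sampling density is $\beta$-Hölder, with $0\le\beta\le1$, and set
$$
\varepsilon_n=\Big(\frac{\log n}{n}\Big)^{\frac2{d+1}}+\Big(\frac{\sigma\log n}{n}\Big)^{\frac2{d+3}}+\Big(\frac{\sigma}{L^{3/2}}\Big)^{1+\beta},
\tag{1.1}
$$
where
$$
L=\log\Big(e+\frac{n\sigma^\gamma}{\log n}\Big),\qquad \gamma=\frac{(1+\beta)(d+3)}2-1 .
$$
For $d\ge2$ and $\sigma\le1/\log n$, the minimax risks for $M$ and for $\partial M$ lie between $c\,\varepsilon_n$ and $C(\varepsilon_n+\sigma^2(D+\log n)^2)$. The extra term is negligible as soon as $\sigma^{1-\beta}(D+\log n)^5\le1$. There are three regimes.

| Noise level | Order of $\varepsilon_n$ |
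|---|---|
| $\sigma\le(\log n/n)^{2/(d+1)}$ | $(\log n/n)^{2/(d+1)}$ |
| $(\log n/n)^{2/(d+1)}\le\sigma\le(\log n/n)^{1/\gamma}$ | $(\sigma\log n/n)^{2/(d+3)}$ |
| $\sigma\ge(\log n/n)^{1/\gamma}$ | $(\sigma/L^{3/2})^{1+\beta}$ |

The answer to (ii) therefore depends on the regularity of the density, which plays no role without noise. In the model of [1], where $\beta=0$, no method with polynomially many samples beats the noise level by more than a logarithmic factor. For Lipschitz densities the accuracy $\sigma^2$ is restored, up to logarithms.

Several ingredients come from earlier work. Perturbing a net until its Delaunay triangulations agree across charts is the method of Boissonnat, Dyer and Ghosh [5]; see also [4]. Cutting along a piecewise linear function appears in [7]. Local averages are used for denoising in [12, 14, 22], and sign changes of a probe functional locate a jump in [17]. Deconvolution by an imaginary shift is due to Stefanski [20]. Our lower bound uses moment matching, as in [10].

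### 1.3 Outline

Section 2 sets up the model. Section 3 presents the procedures and the theorems, and Section 4 discusses their limits. The upper bounds are proved in Section 5. The appendices contain the geometric lemmas, the kernel estimates and the lower bound.

## 2 Framework

We write $\mathrm B(x,r)$ for closed Euclidean balls, $\mathrm d(z,S)$ for the distance to a set, and $\mathrm d_H$ for the Hausdorff distance. The angle between two $d$-planes is the operator norm of the difference of the orthogonal projections onto their directions. An $r$-net of a set is a subset within distance $r$ of each of its points. Nets of discs and spheres are taken of minimal size, up to a factor depending on $d$. Running times count operations on real numbers and evaluations of explicit functions of one variable.

### 2.1 Geometric setting

The reach of a closed set is the largest $\tau$ such that every point at distance less than $\tau$ from it has a unique nearest point in it.

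**Definition 2.1 (Geometric model).** For $1\le d\le D$, $\mathcal M^{d,D}$ is the set of compact connected $d$-dimensional $\mathcal C^2$ submanifolds $M\subset\mathbb R^D$, with possibly empty boundary, such that $M$ and $\partial M$ have reach at least $1$.

This is the model of [1], with the smaller of its two reach bounds as unit of length. For $x\in\partial M$, $\eta_x$ denotes the outward unit vector of $T_xM$ orthogonal to $T_x\partial M$.

**Definition 2.2 ($\varepsilon$-triangulation).** Let $\varepsilon<1$. A finite simplicial complex $\hat M\subset\mathbb R^D$ is an *$\varepsilon$-triangulation* of $M$ if it is a piecewise linear (PL) manifold, possibly with boundary, and $\hat M=\Phi(M)$ for a map $\Phi:\mathbb R^D\to\mathbb R^D$ such that
$$\sup|\Phi-\mathrm{id}|\le\varepsilon,\qquad \mathrm{Lip}(\Phi-\mathrm{id})\le\sqrt\varepsilon .$$

By the contraction principle, the maps $\mathrm{id}+\lambda(\Phi-\mathrm{id})$, $0\le\lambda\le1$, are homeomorphisms of $\mathbb R^D$. Hence $(\hat M,\partial\hat M)$ is ambient isotopic to $(M,\partial M)$. Both $\mathrm d_H(\hat M,M)$ and $\mathrm d_H(\partial\hat M,\partial M)$ are at most $\varepsilon$. Geodesic distances and volumes are preserved up to a factor $1+O(\sqrt\varepsilon)$.

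### 2.2 Statistical model

**Definition 2.3 (Statistical model).** Fix $\beta\in[0,1]$ and $f_{\min},f_{\max},\Lambda>0$. The class $\mathcal P_\beta$ consists of the laws $P$ whose support is some $M\in\mathcal M^{d,D}$ and whose density $f$ with respect to the volume of $M$ satisfies
$$f_{\min}\le f\le f_{\max},\qquad |f(x)-f(y)|\le\Lambda|x-y|^\beta .$$

For $\beta=0$ and $\Lambda=f_{\max}$, the second condition is void, as in [1]. We observe
$$X_i=Y_i+\sigma Z_i,\qquad 1\le i\le n,$$
where the $Y_i\sim P$ and the $Z_i\sim\mathcal N(0,I_D)$ are all independent. The level $\sigma\ge0$ and the parameters of the model are known. For $S=M$ or $S=\partial M$, the minimax risk is
$$\mathcal R_n(S)=\inf_{\hat S}\sup_{P\in\mathcal P_\beta}\mathbb E\big[\mathrm d_H(\hat S,S)\wedge1\big].$$
Estimators may be randomized. The empty set is at distance $0$ from itself and $\infty$ from any other set.

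## 3 Main results

### 3.1 Triangulating a manifold with boundary

The algorithm triangulates a manifold slightly larger than $M$, and then cuts off the excess.

Given a finite set $\mathcal X$, a scale $s$ and $p\in\mathcal X$, choose $p_1,\dots,p_d$ successively in $\mathcal X\cap\mathrm B(p,s)$, each as far as possible from the affine span of $p$ and the previous ones. The span $A_p$ of $p,p_1,\dots,p_d$ is the *local plane* of $p$ at scale $s$.

The input is $\mathcal X$ and an accuracy $\varepsilon$. Put $s=\sqrt\varepsilon$, and let $\alpha_d>0$ be a small constant.

1. **Extension.** Take an $(s/10)$-net of each disc $A_p\cap\mathrm B(p,10s)$. From the union of these nets, extract a maximal $s$-separated subset. Each of its points $v$ inherits the plane of its disc, denoted $A_v$.
2. **Perturbation.** Treat these points one at a time. Project onto $A_v$ the points already treated that lie within $21s$ of $v$. Move $v$ inside $A_v$, by at most $s/10$, to distance at least $\alpha_ds$ from every affine subspace spanned by at most $d$ of the projections, and from every sphere of $A_v$ through $d+1$ affinely independent ones. Call the resulting set $V$.
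3. **Delaunay complex.** Consider $d+1$ points of $V$ with diameter at most $7s$, and let $v$ be the first of them. Keep the simplex they span if its projection on $A_v$ has circumradius at most $3s$, and no point of $V\cap\mathrm B(v,10s)$ projects strictly inside its circumsphere. Let $\mathcal K$ be the union of the simplices kept.
4. **Cut.** For $v\in V$, set
$$g(v)=\max_u\mathrm d(v+20su,\mathcal X)-20s,$$
where $u$ ranges over an $s$-net of the unit vectors parallel to $A_v$. Extend $g$ affinely to each simplex. Output $\hat M=\{z\in\mathcal K:g(z)\le0\}$, subdivided barycentrically.

**Theorem 3.1 (Triangulation with boundary).** *There are constants $c_d,C_d>0$, depending only on $d$, with the following property. Let $M\in\mathcal M^{d,D}$, $0<\varepsilon\le c_d$, and let $\mathcal X$ be finite with $\mathrm d_H(\mathcal X,M)\le\varepsilon$. Then $\hat M$ is a $C_d\varepsilon$-triangulation of $M$. It has at most $C_d\operatorname{vol}(M)\varepsilon^{-d/2}$ simplices and is computed in time $C_dD|\mathcal X|^2$.*

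The theorem involves no probabilistic assumption. In any noise model, an estimator of $M$ with a known error bound can thus be made topologically exact, by applying the theorem to a fine net of it. The result also estimates $\partial M$ at the same rate.

### 3.2 Estimation under noise

#### Intuition

Averaging removes noise in the directions normal to $M$. It does not help across $\partial M$, where one has to find the edge of a blurred density.

Resolving a length $\ell<\sigma$ with a band-limited kernel inflates the variance by $\exp(C\sigma^2/\ell^2)$. At an edge, however, the kernel only needs to decay on the side that carries mass. We can then use entire functions of order $1/2$, for which the cost drops to $\exp(C(\sigma/\ell)^{2/3})$. This gives the resolution $\ell\approx\sigma/L^{3/2}$. Within one resolution length the density varies by $\ell^\beta$, so the edge can be placed within $\ell^{1+\beta}$.

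#### The estimator

The constants $c_0,c_1,C_1,K_0,K_1,K_2$ below are fixed in Section 5.2. Set
$$\bar\varepsilon_n=\varepsilon_n+\sigma^2(D+\log n)^2,\qquad \varepsilon=K_0\bar\varepsilon_n,\qquad h=\sqrt\varepsilon,$$
$$\ell=\varepsilon\vee\frac{\sigma}{(1\vee c_0L)^{3/2}},\qquad m=1\vee(\sigma/\ell)^{2/3}.$$
Define the entire functions
$$G(z)=\Big(\frac{\sin\sqrt z}{\sqrt z}\Big)^8e^{-z^2/(4m^3)},\qquad H(z)=(zG(z))' .$$
For $F\in\{G,H\}$, let $F^\sharp(z)=\mathbb E\,F(z+i\sigma\zeta/\ell)$, with $\zeta\sim\mathcal N(0,1)$. Split the data into three batches of size $n'=\lfloor n/3\rfloor$.

1. **Local means.** For each point $x$ of the first batch, select each $X_j$ of the second batch independently with probability $e^{-|X_j-x|^2/2h^2}$. With $\bar X$ the mean of the selected points, put
$$b(x)=x+(1+\sigma^2/h^2)(\bar X-x).$$
Let $\mathcal B$ be the set of these points.
2. **Candidates.** For $b\in\mathcal B$, let $A_b$ be its local plane in $\mathcal B$ at scale $100C_1h$. The *candidates* of $b$ form an $h^2$-net of $A_b\cap\mathrm B(b,2C_1h)$.
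3. **Tests.** Take a candidate $y$ of $b$, and a direction $u$ in an $h$-net of the unit vectors parallel to $A_b$. Use orthonormal coordinates $(t,v)\in\mathbb R\times\mathbb R^{d-1}$ on $A_b$, with origin $y$ and first axis $u$. Write $t(X),v(X)$ for the coordinates of the projection of $X$. For each of the $2^{d-1}$ cubes $\mathcal C=\prod_k(\pm[h,2h])$, compute on the third batch
$$\hat T_F=\frac1{n'\ell h^{d-1}}\sum_jF^\sharp\Big(\frac{t(X_j)-a_F}\ell\Big)\mathbf 1\big\{v(X_j)\in\mathcal C,\ |X_j-y|\le(3\sqrt d+2)h\big\},$$
where $a_G=-K_1\ell$ and $a_H=0$. The cube *fires* if $\hat T_G>2c_1$ or $\hat T_H>K_2\varepsilon/\ell$. Discard $y$ if, for some $u$, no cube fires.
4. **Triangulation.** Run the algorithm of Section 3.1 on the remaining candidates, with accuracy a suitable multiple of $\varepsilon$.

If a step is undefined or exceeds its allotted time, return $\{X_1\}$.

**Theorem 3.2 (Upper bound).** *There are $c,C>0$, depending only on $(d,\beta,f_{\min},f_{\max},\Lambda)$, with the following property. Let $n\ge3$, $\sigma\ge0$ and $D\ge d$ satisfy $\bar\varepsilon_n\le c$. For every $P\in\mathcal P_\beta$, with probability at least $1-n^{-2}$, the estimator is a $C\bar\varepsilon_n$-triangulation of $M$. It is computed in time $CDn^4$. In particular,*
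$$\mathcal R_n(M)\vee\mathcal R_n(\partial M)\le C\big(\varepsilon_n+\sigma^2(D+\log n)^2\big).$$

The noise need not vanish. For a fixed small $\sigma$, about $\sigma^{-\gamma}\log(1/\sigma)$ samples give the exact topology and an error of order $\sigma^{1+\beta}+\sigma^2(D+\log(1/\sigma))^2$.

### 3.3 Optimality

**Theorem 3.3 (Lower bound).** *Let $2\le d\le D$. Assume that $f_{\min}$ is small enough and $f_{\max}$ large enough in terms of $d$. There are $c,n_0>0$, depending only on $(d,\beta,\Lambda)$, such that for $n\ge n_0$ and $0\le\sigma\le1/\log n$,*
$$\mathcal R_n(M)\wedge\mathcal R_n(\partial M)\ge c\,\varepsilon_n .$$

Since $\varepsilon_n\ge c\,\sigma^{1+\beta}(\log n)^{-3}$, the two theorems give the following.

**Corollary 3.4 (Minimax rate).** *Under the assumptions of Theorem 3.3, suppose that $\sigma^{1-\beta}(D+\log n)^5\le1$, or more generally that $\sigma^2(D+\log n)^2=O(\varepsilon_n)$. Then*
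$$\mathcal R_n(M)\asymp\mathcal R_n(\partial M)\asymp\varepsilon_n,$$
*with constants independent of $n$, $\sigma$ and $D$. In all cases, the two bounds differ by a factor at most $C(D+\log n)^5$.*

For $\sigma=0$ this recovers the rate of [1] and shows that its logarithm is necessary when $d\ge2$.

## 4 Conclusion and further perspectives

Manifolds with boundary can be reconstructed from noisy samples with the right topology, in polynomial time and at the optimal rate. The boundary has a real statistical cost. For closed manifolds, the first step of the estimator already brings the error down to $\sigma^2(D+\log n)$ for any density in $\mathcal P_0$ (Remark 5.6). With a boundary, the attainable power of $\sigma$ is $1+\beta$.

Some questions remain open here. We do not determine the exact rate when $\sigma^2(D+\log n)^2$ exceeds $\varepsilon_n$. This excludes fixed $\sigma$ with $n\to\infty$, and leaves a logarithmic gap for $\beta=1$ in the third regime. The estimator uses $\sigma$ and $\beta$, and adaptation to them is not addressed. Finally, the constants grow quickly with $d$, and we have not tried to make the algorithms practical.

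## 5 Proofs of the upper bounds

The facts (F1)–(F3) and Lemmas A.1 and A.2 are in Appendix A.

### 5.1 Proof of Theorem 3.1

Here all constants depend only on $d$, and $s$ is small in terms of $d$. We call a map *flat* if it is $O(s^2)$ in supremum norm and $O(s)$-Lipschitz.

A *chart* is either a plane $x+T_xM$, based at $x\in M$, or a plane $A_v$, based at the vertex $v$. Every vertex is within $11s$ of $M$. By Lemma A.2 and (F1):

> (∗) Two charts whose base points are $O(s)$ apart make an angle $O(s)$. A vertex, or a point of $M$, within $O(s)$ of the base point of a chart is within $O(s^2)$ of that chart.

Vertices stay $0.8s$-separated throughout Step 2. By (∗), a ball of radius $O(s)$ therefore contains $O(1)$ of them, and each move has to avoid $O(1)$ subspaces and spheres. The $2\alpha_ds$-neighbourhood of any of these occupies volume $O(\alpha_ds^d)$ in a disc of radius $s/20$. For small $\alpha_d$, a valid position thus exists, and one can be found in an $\alpha_ds$-net.

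Recall that the power of a point $\xi$ with respect to a sphere of centre $o$ and radius $R$ is $|\xi-o|^2-R^2$.

**Lemma 5.1 (Stability).** *Let $S\subset V$ have diameter at most $20s$, and project it on a chart based within $O(s)$ of it.*

*(a) If $|S|=j+1\le d+1$, the projected simplex has $j$-volume at least $cs^j$. If $j=d$, its circumradius changes by $O(s^2)$ from one chart to another.*

*(b) If $|S|=d+2$, the power of each point with respect to the sphere through the others is at least $cs^2$ in absolute value. Its sign does not depend on the chart.*

*Proof.* By (∗), the projections on two charts agree up to a rigid motion and displacements $O(s^2)$. So $j$-volumes change by $O(s^{j+1})$. In the chart of the vertex of $S$ treated last, that vertex is at distance at least $\alpha_ds$ from the span of the others. The volume bound follows by induction on $j$. Given this bound, circumcentres and circumradii change by $O(s^2)$, and powers by $O(s^3)$.

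For (b), consider the determinant with rows $(1,\xi,|\xi|^2)$, where $\xi$ ranges over the projected points. Whichever point is singled out, its absolute value is $d!$ times the absolute power of that point times the volume of the simplex of the others. In the chart of the last vertex, the power of that vertex is at least $\alpha_d^2s^2$ in absolute value. So the determinant, and hence all the powers, are bounded below as claimed in that chart. The bounds and the signs survive a change of $O(s^3)$. ∎

**Lemma 5.2 (Local graphs).** *For $x\in M$ there is a flat PL map $\phi_x:T_xM\cap\mathrm B(0,5s)\to(T_xM)^\perp$ whose graph $\{x+\xi+\phi_x(\xi)\}$ is contained in $\mathcal K$ and contains $\mathcal K\cap\mathrm B(x,5s)$. Two simplices that meet in $\mathrm B(x,5s)$ intersect in a common face.*

*Proof.* Project $V\cap\mathrm B(x,30s)$ on $x+T_xM$, and let $\mathcal D$ be a Delaunay triangulation of the image. Let $\Delta$ be the disc of radius $5s$ about $x$ in this plane.

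Some $p\in\mathcal X$ is within $s^2$ of $x$, and every point of the disc of $p$ is within $1.2s$ of a vertex. Hence every point of the plane within $8s$ of $x$ is at distance less than $2s$ from a projected vertex. It follows that $\mathcal D$ covers $\Delta$. Moreover, a $d$-simplex of $\mathcal D$ that meets $\Delta$ has circumradius at most $2s$. Otherwise its circumball would contain an empty open ball of radius $2s$ centred within $7s$ of $x$.

The vertices of such a simplex have diameter at most $5s$, and all vertices within $10s$ of them lie in $\mathrm B(x,30s)$. By Lemma 5.1 they pass the test of Step 3.

Conversely, consider a simplex kept in Step 3 that meets $\mathrm B(x,5s)$, with first vertex $v$. In the chart at $x$ its circumradius is at most $3s+O(s^2)$. The other vertices within $10s$ of $v$ have positive power by Lemma 5.1. Those farther from $v$ project outside the circumball, by (∗). So the projected simplex belongs to $\mathcal D$.

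Let $\phi_x$ interpolate the normal coordinates of the vertices over $\mathcal D$. These coordinates are $O(s^2)$, and the simplices have heights at least $cs$ by Lemma 5.1(a). So $\phi_x$ is flat. ∎

Thus $N=\{z\in\mathcal K:\mathrm d(z,M)<5s\}$ is a $d$-manifold without boundary, on which $g$ is well defined and continuous.

**Lemma 5.3 (The cut).** *Let $z$ belong to a simplex of $\mathcal K$.*

*(a) If $g(z)\le0$, then $\mathrm d(z,M)=O(s^2)$. If $g(z)=0$, then $\mathrm d(z,\partial M)=O(s^2)$.*

*(b) If $\mathrm d(z,M)=O(s^2)$ and $\mathrm d(z,\partial M)\ge s$, then $g(z)<0$.*

*(c) For $x\in\partial M$, the function $\xi\mapsto g(x+\xi+\phi_x(\xi))-\langle\xi,\eta_x\rangle$ is flat.*

*Proof.* Let $x\in\partial M$, and let $v$ be a vertex within $O(s)$ of $x$. By (∗) and Lemma A.1(b),
$$\mathrm d(v+20su,\mathcal X)=\big(\langle v-x,\eta_x\rangle+20s\langle u,\eta_x\rangle\big)_++O(s^2).$$
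The maximum of $\langle u,\eta_x\rangle$ over the net is $1+O(s)$. Therefore
$$g(v)=\max\big(\langle v-x,\eta_x\rangle,-20s\big)+O(s^2).\tag{5.1}$$
The vertices used in $\phi_x$ lie in $\mathrm B(x,13s)$, so the function in (c) is $O(s^2)$ at each of them. It is affine on each simplex, hence flat.

Suppose that $\mathrm d(z,\partial M)\ge200s$. Apply the first part of Lemma A.1(b) with $r=45s$, at a point of $M$ nearest to $z$. It gives $\mathrm d(z,M)=O(s^2)$, and $g=-20s+O(s^2)$ at the vertices of the simplex of $z$. So (a) and (b) hold.

Otherwise, let $x$ be the point of $\partial M$ nearest to $z$. Since $z-x$ is orthogonal to $T_x\partial M$, (∗) gives $z=x+t\eta_x+O(s^2)$ for some real $t$. Then
$$\mathrm d(z,\partial M)=|t|+O(s^2),\qquad\mathrm d(z,M)=t_++O(s^2).$$
Simplices have diameter at most $7s$. By (5.1), $g(z)=t+O(s^2)$ if $t\ge-13s$, and $g(z)\le-5s$ if $t<-13s$. Both claims follow. ∎

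In particular $\hat M\subset N$. Let $\Sigma=\{g=0\}$. For $x\in\partial M$, write $\xi=\xi'+t\eta_x$ with $\xi'\in T_x\partial M$. By (c), in the cylinder $\{|\xi'|<2s,\ |t|<2s\}$,
$$g(x+\xi+\phi_x(\xi))\ \text{ has the sign of }\ t-\chi_x(\xi'),\tag{5.2}$$
for a flat PL function $\chi_x$. Hence $\hat M$ is a PL manifold with boundary $\Sigma$. In $\mathrm B(x,s)$, the set $\Sigma$ is the graph of a flat map over $x+T_x\partial M$.

It remains to construct $\Phi$.

**Lemma 5.4 (Sliding onto a graph).** *Let $(S,\Gamma)$ be $(M,N)$ or $(\partial M,\Sigma)$, and let $\Pi_x$ be the orthogonal projection onto $T_xS$. Let $w:S\to\mathbb R^D$ be flat. For $x\in S$, let $\psi(x)$ be the unique point of $\Gamma\cap\mathrm B(x,s)$ with $\Pi_x(\psi(x)-x)=\Pi_xw(x)$. Then $a=\psi-\mathrm{id}$ is flat.*

*Proof.* In $\mathrm B(x,s)$, $\Gamma$ is a flat graph over $x+T_xS$. So $\psi$ is well defined and $a=O(s^2)$. This already gives the Lipschitz bound for $|x-x'|\ge s/2$. For closer points, (F1) gives
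$$\Pi_x(a(x)-a(x'))=\Pi_xw(x)-\Pi_{x'}w(x')+(\Pi_{x'}-\Pi_x)a(x')=O(s|x-x'|).$$
Both $\psi(x)$ and $\psi(x')$ lie on the graph at $x$, so
$$|\Pi_x^\perp(\psi(x)-\psi(x'))|=O(s)\,|\Pi_x(\psi(x)-\psi(x'))|=O(s|x-x'|).$$
Finally, $|\Pi_x^\perp(x-x')|\le|x-x'|^2/2$ by (F1). ∎

A flat map on a subset of $\mathbb R^D$ extends to a flat map on $\mathbb R^D$ with the same bounds. Indeed, one applies Kirszbraun's theorem and then projects onto a ball.

Apply Lemma 5.4 to $(\partial M,\Sigma)$ with $w=0$, to obtain $\psi_\partial$. This map is onto $\Sigma$: by Lemma 5.3(a), each $z\in\Sigma$ is the image of its nearest point in $\partial M$. Now let $w$ be a flat extension of $\psi_\partial-\mathrm{id}$, with $w=0$ if $\partial M=\emptyset$. Apply the lemma to $(M,N)$ with this $w$, to obtain $\psi$. By uniqueness, $\psi=\psi_\partial$ on $\partial M$. Extend $\psi-\mathrm{id}$ to a flat map $\Phi-\mathrm{id}$ on $\mathbb R^D$. Then $\Phi$ is a homeomorphism, $\Phi(M)\subset N$ and $\Phi(\partial M)=\Sigma$.

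*The inclusion $\Phi(M)\subset\hat M$.* By injectivity, $g\circ\Phi$ does not vanish on the connected set $M\setminus\partial M$. By Lemma 5.3(b), it is negative at points of $M$ at distance at least $2s$ from $\partial M$. Such points exist. For $x\in\partial M$, the point $x-3s\eta_x$ is at distance $3s$ from $\partial M$ and $O(s^2)$ from $M$. Hence $g\circ\Phi<0$ on $M\setminus\partial M$.

*The reverse inclusion.* Let $z\in\hat M\setminus\Sigma$. We define a point $x$ and a set $U$ in two cases.

- If $\mathrm d(z,\partial M)\ge s$, let $x\in M$ be nearest to $z$. Let $U$ be the graph of $\phi_x$ over the open disc of radius $s/2$.
- Otherwise, let $x\in\partial M$ be nearest to $z$. Let $U$ be the graph of $\phi_x$ over the part $\{t<\chi_x(\xi')\}$ of the cylinder in (5.2).

In both cases $U$ is connected and open in $N$, contains $z$, and misses $\Sigma$. It also contains $\Phi(x')$ for every $x'\in M\setminus\partial M$ close enough to $x$. The set $U\cap\Phi(M)=U\cap\Phi(M\setminus\partial M)$ is closed in $U$ by compactness, and open by invariance of domain. So it equals $U$, and $z\in\Phi(M)$.

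*Size and time.* By Lemma A.1(c), $|V|=O(\operatorname{vol}(M)s^{-d})$ and $|\mathcal X|\ge c\operatorname{vol}(M)s^{-2d}$. Each vertex lies in $O(1)$ simplices. Steps 1–3 take time $O(D|\mathcal X|^2)$. Step 4 takes time $O(|V|s^{1-d}D|\mathcal X|)=O(D|\mathcal X|^2)$. ∎

### 5.2 Proof of Theorem 3.2

Constants now depend on the parameters of the model, but not on $n$, $\sigma$, $D$ or $K_0$. The constant $K_0$ is chosen last. We then take $\varepsilon$ small, which forces $n$ to be large. By Theorem 3.1, it suffices to show that the remaining candidates are within Hausdorff distance $O(\varepsilon)$ of $M$.

#### Local means

**Lemma 5.5.** *There are constants $K,C_1\ge1$ with the following property. Suppose that $h$ is small and*
$$nh^d\ge K\log n,\qquad \sigma^2(D+\log n)\le (h^2/K)\wedge nh^{d+4}.$$
*Then, with probability at least $1-n^{-3}$, every point of $\mathcal B$ is within $C_1h^2$ of $M$, and every point of $M$ is within $C_1h$ of $\mathcal B$.*

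*Proof.* By Lemma A.1(c), $P(\mathrm B(x,r))\le Cr^d$ for all $x$ and $r$, and $P(\mathrm B(x,r))\ge cr^d$ for $x\in M$ and small $r$. By a union bound, with probability $1-O(n^{-4})$ the first batch satisfies $\sigma|Z_i|\le h$ for all $i$, and its $Y_i$ form an $h$-net of $M$. Condition on this batch, and fix one of its points $x$.

Let $\kappa^2=h^2/(h^2+\sigma^2)$, and let $\varphi_\sigma$ be the density of $\mathcal N(0,\sigma^2I_D)$. Completing the square gives
$$e^{-|X-x|^2/2h^2}\varphi_\sigma(X-Y)=\kappa^De^{-|Y-x|^2/2(h^2+\sigma^2)}\,\varphi_{\kappa\sigma}\big(X-x-\kappa^2(Y-x)\big),$$
and $\kappa^D\ge1/2$. This identity has three consequences, which also hold for $\sigma=0$.

- Each point is selected with probability at least $ch^d$.
- The selected $Y_j$ are i.i.d., with law proportional to $e^{-|y-x|^2/2(h^2+\sigma^2)}P(dy)$. Under this law, $\mathbb E\,e^{|Y-x|^2/8h^2}\le C$.
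- Given the selected $Y_j$, with number $k$ and mean $\bar Y$, the point $b(x)$ has law $\mathcal N(\bar Y,\sigma^2I_D/(\kappa^2k))$.

By Chernoff bounds, with probability $1-O(n^{-5})$,
$$k\ge cnh^d,\qquad\frac1k\sum_j|Y_j-x|^2\le Ch^2,\qquad|b(x)-\bar Y|^2\le C\frac{\sigma^2(D+\log n)}{nh^d}\le Ch^4 .$$
Let $q$ be the point of $M$ nearest to $\bar Y$. Both $\bar Y$ and $q$ are within $O(h)$ of $x$. Averaging (F2) over the selected $Y_j$ gives
$$|\bar Y-q|\le\frac1{2k}\sum_j|Y_j-q|^2=O(h^2).$$
A union bound over $x$ ends the proof. ∎

Our choice of $h$ satisfies the hypotheses when $K_0$ is large. Indeed, $nh^{d+1}\ge K_0\log n$, $\sigma(D+\log n)\le h/\sqrt{K_0}$ and $\sigma\le nh^{d+3}$. From now on we condition on the first two batches, and assume the conclusion of the lemma.

**Remark 5.6 (Empty boundary).** If $\partial M=\emptyset$, Lemmas A.1(b) and A.2 show that the set of all candidates is within Hausdorff distance $O(h^2)$ of $M$, for any $h$ allowed by Lemma 5.5. So when the estimator has no boundary, one may rerun it with the smallest such $h$ and without tests. The error is then of order
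$$(\log n/n)^{2/d}+\big(\sigma^2(D+\log n)/n\big)^{2/(d+4)}+\sigma^2(D+\log n).$$

#### The local model

Fix $b\in\mathcal B$. Let $x\in M$ be nearest to $b$, let $\pi$ be the projection on $A_b$, and put
$$r=(2C_1+3\sqrt d+4)h,\qquad M_b=M\cap\mathrm B(x,2r),\qquad\Omega=\pi(M_b).$$
By Lemma A.2 and (F1), the points of $M_b$ are within $O(\varepsilon)$ of $A_b$, and their tangent spaces make an angle $O(h)$ with it. So $\pi$ is bi-Lipschitz on $M_b$, with Jacobian $1-O(\varepsilon)$. The image under $\pi$ of the restriction of $P$ to $M_b$ therefore has a density $p$ on $\Omega$ with
$$f_{\min}\le p\le C,\qquad|p(\xi)-p(\xi')|\le C(|\xi-\xi'|^\beta+\varepsilon).\tag{5.3}$$
Lemma A.1(a) gives a function $\delta$ on $A_b$, either affine with unit gradient or identically $-\infty$, such that
$$\{\delta\le-C_2\varepsilon\}\subset\Omega\subset\{\delta\le C_2\varepsilon\}\quad\text{inside }\mathrm B(\pi x,r).\tag{5.4}$$

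Put $\varsigma=\ell m^{3/2}=\varepsilon\vee\sigma$. When $K_0$ is large in terms of $c_0$,
$$\varepsilon\le\ell,\qquad\ell^{1+\beta}\le\varepsilon,\qquad \ell/h\le\varsigma/h\le h\vee(1/\log n).\tag{5.5}$$
Moreover, for any fixed constants $C,c>0$ and $\varepsilon$ small enough,
$$e^{Cm}e^{-ch^2/\varsigma^2}\le\varepsilon^{d+2}.\tag{5.6}$$
Indeed, if $\sigma\le\varepsilon$, then $m=1$ and $h^2/\varsigma^2=1/\varepsilon$. Otherwise $h^2/\varsigma^2\ge\log^2n$, while $m=O(\log n)$ and $\varepsilon\ge1/n$.

#### Concentration

Consider a test $(y,u,\mathcal C)$. Let $\mathcal C^+=\prod_k(\pm[0,3h])$, with the same signs as $\mathcal C$, and let $\mathcal W=[-h,h]\times\mathcal C^+$. This window lies in $\mathrm B(\pi x,r)$. Let $\omega(v)$ be the probability that $v+\mathcal N(0,\sigma^2I_{d-1})$ falls in $\mathcal C$. Then $\omega\ge3^{1-d}$ on $\mathcal C$. Define
$$T_F=\frac1{\ell h^{d-1}}\int_{\mathcal W\cap\Omega}F\Big(\frac{t-a_F}\ell\Big)\omega(v)\,p(t,v)\,dt\,dv,$$
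and set $c_1=1\wedge(3^{-d}f_{\min}/8)$.

**Lemma 5.7.** *For suitable $c_0$ and $K_0$, with probability at least $1-n^{-3}$, all the statistics satisfy $|\hat T_F-T_F|<c_1\varepsilon/\ell$.*

*Proof.* Let $\Xi$ be a term of the sum defining $\hat T_F$, for an observation $X=Y+\sigma Z$. Let $\Xi^\circ$ be the same term, with the condition on $|X-y|$ replaced by the condition $\{Y\in M_b,\ \pi Y\in\mathcal W\}$. The $t$ and $v$ components of the noise are independent. So Lemma B.1(c) gives $\mathbb E\,\Xi^\circ=\ell h^{d-1}T_F$.

Suppose that $\sigma|Z|\le h/2$. If $Y\in M_b$ and $\pi Y\in\mathcal W$, then $\Xi=\Xi^\circ$. If not, then $\Xi^\circ=0$, and $\Xi\neq0$ forces $Y\in M_b$ and $v(Y)\in\mathcal C^+$. In that case $|t(Y)|>h$, so $|t(X)-a_F|\ge h/4$, and $|\Xi|\le e^{Cm}e^{-ch^2/\varsigma^2}$ by Lemma B.1(c).

Also $\mathbb P(\sigma|Z|>h/2)\le e^{-ch^2/\varsigma^2}$, and both variables are bounded by $e^{Cm}$. By (5.6), $\mathbb E|\Xi-\Xi^\circ|$ and $\mathbb E|\Xi-\Xi^\circ|^2$ are $O(\varepsilon^{d+2})$. The bias of $\hat T_F$ is thus $O(\varepsilon^2)$.

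On the event $\{Y\in M_b,\pi Y\in\mathcal W\}$, the variable $t(X)$ has a sub-density bounded by $Ch^{d-1}$. Hence $\mathbb E\,\Xi^2\le e^{Cm}\ell h^{d-1}$. Put
$$Q=\frac{n\varepsilon^{(d+3)/2}}{\ell\log n},\qquad\text{so that}\qquad\frac{\log n}{n\ell h^{d-1}}=\frac{(\varepsilon/\ell)^2}{Q}.$$
If $Q\ge1$, Bernstein's inequality gives, with probability at least $1-n^{-7}$,
$$|\hat T_F-\mathbb E\hat T_F|\le e^{C_3m}Q^{-1/2}\varepsilon/\ell .$$
Take $c_0=1/(4C_3)$. Since $m\le1\vee c_0L$, we have $e^{2C_3m}\le Ce^{L/2}$.

We bound $Q$ from below in two ways. The first two terms of (1.1) and $\ell\le\varepsilon\vee\sigma$ give $Q\ge K_0$. The third term and $\ell\le\varepsilon^{1/(1+\beta)}$ give
$$Q\ge\frac{n\varepsilon^{\gamma/(1+\beta)}}{\log n}\ge\frac{n\sigma^\gamma L^{-3\gamma/2}}{\log n}=(e^L-e)L^{-3\gamma/2}.$$
Use the second bound when $L$ exceeds a large constant, and the first otherwise. For $K_0$ large, this yields $e^{C_3m}Q^{-1/2}\le c_1/2$.

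Finally $h^{-d}\le n$, so there are $O(n^2)$ candidates and $O(n^3)$ tests. A union bound concludes. ∎

#### Correctness of the tests

When $\delta$ is finite, write it in the coordinates of a test as
$$\delta(t,v)=\delta(y)-\alpha t-\langle\nu,v\rangle,\qquad\alpha^2+|\nu|^2=1 .$$
For $\alpha\ge1/2$, let $\theta(v)=\delta(0,v)/\alpha$, which approximates the position of the edge above $v$. Let $\Omega_v=\{t:(t,v)\in\mathcal W\cap\Omega\}$.

**Lemma 5.8.** *Fix $R\ge0$. Suppose that $\alpha\ge1/2$, $v\in\mathcal C^+$ and $\theta=\theta(v)\ge-R\ell$. Then, for some $p_v\ge f_{\min}$,*
$$\frac1\ell\int_{\Omega_v}H(t/\ell)\,p(t,v)\,dt=-p_v\,\frac\theta\ell\,G(\theta/\ell)+O_R(\varepsilon/\ell).$$

*Proof.* By (5.4), $[\theta+2C_2\varepsilon,h]\subset\Omega_v\subset[\theta-2C_2\varepsilon,h]$. All arguments of $H$ below are at least $-R-2C_2$, so Lemma B.1(b) applies.

Let $t_0=0\vee(\theta+2C_2\varepsilon)$. Put $p_v=p(t_0,v)$ if $t_0\le h$. Otherwise put $p_v=f_{\min}$, and note that $\Omega_v$ has length $O(\varepsilon)$. For $t\in\Omega_v$ we have $|t-t_0|\le|t|+4C_2\varepsilon$. By (5.3) and (5.5), replacing $p(t,v)$ by $p_v$ costs $O_R(\ell^\beta+\varepsilon/\ell)=O_R(\varepsilon/\ell)$.

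Replacing $\Omega_v$ by $[\theta,\infty)$ costs $O_R(\varepsilon/\ell+e^{-h^2/8\varsigma^2})$, which is $O_R(\varepsilon/\ell)$ by (5.6). Finally, $\int_z^\infty H=-zG(z)$. ∎

Assume now the conclusion of Lemma 5.7.

*Candidates with $\delta(y)\ge(C_2+3\sqrt d)\varepsilon$ are discarded.* Choose $u$ within $h$ of $-\nabla\delta$, so that $\alpha\ge1/2$ and $|\nu|\le h$. For every cube, $\delta(0,v)\ge C_2\varepsilon$ on $\mathcal C^+$. Hence $\theta\ge0$ and $\mathcal W\cap\Omega\subset\{t\ge0\}$.

By Lemma B.1(b), $T_G\le C\int_{K_1}^\infty G\le c_1$ once $K_1\ge1$ is large enough. By Lemma 5.8 with $R=0$, and since $G\ge0$, we have $T_H\le(K_2-1)\varepsilon/\ell$ once $K_2$ is large enough. This fixes $K_1$ and $K_2$, and no cube fires.

*Candidates with $\delta(y)\le-K_3\varepsilon$ are kept, if $K_3\ge C_2$ is large enough.* Fix any $u$. Since $G\ge0$ on $\mathbb R$ and $G\ge1/6$ on $[0,1]$, a cube satisfies $T_G\ge4c_1$, and so fires, whenever
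$$[-K_1\ell,(1-K_1)\ell]\times\mathcal C\subset\Omega.\tag{5.7}$$
This settles the case $\delta\equiv-\infty$. Otherwise, choose the cube for which $\nu_kv_k\ge0$ for all $k$ on $\mathcal C^+$. Let $\Theta=|\delta(y)|+h\sum_k|\nu_k|$. Then
$$-\delta(0,v)\ge\Theta\ \text{ on }\mathcal C,\qquad K_3\varepsilon\le-\delta(0,v)\le3\Theta\ \text{ on }\mathcal C^+ .$$
If $\Theta\ge(K_1+C_2)\ell$, then (5.7) follows from (5.4). If not, then $|\nu|=O(\ell/h)$ is small by (5.5), so $|\alpha|\ge1/2$. Two cases remain.

- If $\alpha\le-1/2$, then $\delta(t,v)\le-K_3\varepsilon$ for $t\le0$ and $v\in\mathcal C$, and (5.7) holds again.
- If $\alpha\ge1/2$, then $-R\ell\le\theta\le-K_3\varepsilon$ on $\mathcal C^+$, with $R=6(K_1+C_2)$. Lemmas 5.8 and B.1(a) give $T_H\ge(cK_3-C)\varepsilon/\ell$, where $c$ and $C$ do not depend on $K_3$. For large $K_3$ this exceeds $(K_2+1)\varepsilon/\ell$, and the cube fires.

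*Conclusion.* A remaining candidate has $\delta(y)\le C\varepsilon$. By (5.4), it is within $O(\varepsilon)$ of $\Omega$, and hence of $M$.

Conversely, let $x'\in M$, and take $b\in\mathcal B$ within $C_1h$ of it. Then $|x'-\pi x'|=O(\varepsilon)$ and $\delta(\pi x')\le C_2\varepsilon$. If $\delta$ is finite, move $\pi x'$ by $(C_2+K_3+1)\varepsilon$ in the direction $-\nabla\delta$. The candidate of $b$ nearest to the resulting point has $\delta\le-K_3\varepsilon$, so it is kept. It lies within $O(\varepsilon)$ of $x'$.

Theorem 3.1 now applies. Each of the $O(n^3)$ tests costs $O(Dn)$, and triangulating $O(n^2)$ points costs $O(Dn^4)$. The risk bound follows because $n^{-2}\le\varepsilon_n$. It is trivial when $\bar\varepsilon_n>c$. ∎

## Appendix A. Intermediate geometric results

Let $M\in\mathcal M^{d,D}$. We use three known facts. The numbering of [1] is that of its arXiv version.

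**(F1)** ([13, Theorem 4.18]; [1, Propositions A.2 and B.1].) For $S\in\{M,\partial M\}$ and $x,y\in S$,
$$\mathrm d(y-x,T_xS)\le|y-x|^2/2,\qquad\angle(T_xS,T_yS)\le2|x-y|.$$

**(F2)** ([13, Theorem 4.8(7)].) If $\mathrm d(z,M)<1$ and $q\in M$ is nearest to $z$, then for all $y\in M$,
$$\langle y-q,z-q\rangle\le|y-q|^2|z-q|/2 .$$

**(F3)** ([1, Lemmas A.6 and A.7].) Let $x\in M$, and let $\pi$ be the projection on an affine $d$-plane $A$ with $\angle(A,T_xM)\le1/8$. Put $E=\pi(M\cap\mathrm B(x,1/16))$.

- The set $E$ contains the disc of $A$ with centre $\pi x$ and radius $\frac45(\frac1{16}\wedge\mathrm d(x,\partial M))$.
- If $x\in\partial M$, there is a unit vector $\eta$ parallel to $A$ such that $E$ contains the disc of radius $1/40$ about $\pi x-\eta/40$, and misses the open disc of radius $1/40$ about $\pi x+\eta/40$. If $A$ is parallel to $T_xM$, then $\eta=\eta_x$.

**Lemma A.1 (Flat model).** *Let $x\in M$, and let $r>0$ be smaller than a suitable absolute constant.*

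*(a) Let $\pi$ be the projection on an affine $d$-plane $A$ with $\angle(A,T_xM)\le1/16$, and let $\Omega=\pi(M\cap\mathrm B(x,2r))$. There is a function $\delta$ on $A$, affine with unit gradient or identically $-\infty$, such that*
$$\{\delta\le-180r^2\}\subset\Omega\subset\{\delta\le180r^2\}\quad\text{inside }\mathrm B(\pi x,r).$$

*(b) Let $z\in(x+T_xM)\cap\mathrm B(x,r)$. If $\mathrm d(x,\partial M)\ge2r$, then $\mathrm d(z,M)=O(r^2)$. If $x\in\partial M$, then $\mathrm d(z,M)=\langle z-x,\eta_x\rangle_++O(r^2)$.*

*(c) The set $\Omega$ contains a disc of radius $r/4$. Moreover, $\operatorname{vol}(M\cap\mathrm B(x,r))\asymp r^d$, with constants depending only on $d$.*

*Proof.* (a) For $y,y'\in M\cap\mathrm B(x,1/8)$, (F1) bounds the component of $y-y'$ orthogonal to $A$ by $(\frac1{16}+\frac14+\frac18)|y-y'|$. Hence
$$|\pi y-\pi y'|\ge|y-y'|/2.\tag{A.1}$$
In particular, a point of $M\cap\mathrm B(x,1/8)$ that projects into $\mathrm B(\pi x,r)$ lies in $\mathrm B(x,2r)$.

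If $\mathrm d(x,\partial M)\ge2r$, the first part of (F3) allows $\delta\equiv-\infty$. Otherwise, apply its second part at a nearest point $x_0\in\partial M$, and put $\delta(\xi)=\langle\xi-\pi x_0,\eta\rangle$. The two discs are $\{\delta\le-20|\xi-\pi x_0|^2\}$ and $\{\delta>20|\xi-\pi x_0|^2\}$. On $\mathrm B(\pi x,r)$ we have $|\xi-\pi x_0|\le3r$, which gives the claim.

(b) Take $A=x+T_xM$. By (F1), the points of $\Omega$ are within $O(r^2)$ of $M$. This gives the first claim. For the second, use (a) with radius $2r$ and $\delta=\langle\cdot-x,\eta_x\rangle$. The point $z-(\delta(z)_++720r^2)\eta_x$ belongs to $\Omega$, which gives the upper bound. A point $y\in M$ nearest to $z$ lies in $\mathrm B(x,2r)$, so $\delta(\pi y)\le720r^2$. This gives the lower bound.

(c) If $\delta\equiv-\infty$, the first claim is clear. Otherwise $\delta(\pi x)\le180r^2$, and the disc of radius $r/4$ about $\pi x-(r/2)\nabla\delta$ lies in $\Omega$. This gives the lower bound on the volume. The upper bound follows from (A.1). ∎

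**Lemma A.2 (Local planes).** *Let $s$ be small in terms of $d$. Suppose that every point of $\mathcal X$ is within $s^2$ of $M$, and that every point of $M$ is within $s/100$ of $\mathcal X$. Let $p\in\mathcal X$, and let $x\in M$ be nearest to $p$. Then the local plane $A_p$ at scale $s$ has dimension $d$, and $\angle(A_p,T_xM)\le C_ds$.*

*Proof.* By Lemma A.1(c), the projection of $M\cap\mathrm B(x,s/2)$ on $x+T_xM$ contains a $d$-disc of radius $s/16$. Any affine subspace of dimension less than $d$ is at distance at least $s/16$ from some point of this disc. By (F1), it is then at distance at least $s/20$ from some point of $\mathcal X\cap\mathrm B(p,s)$.

So the vectors $p_i-p$ have lengths at most $s$ and Gram–Schmidt heights at least $s/20$. Their matrix has least singular value at least $c_ds$. By (F1), their components normal to $T_xM$ are $O(s^2)$. The angle bound follows. ∎

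## Appendix B. Edge kernels

**Lemma B.1.** *Let $m\ge1$, $0\le\lambda\le m^{3/2}$, $R\ge0$ and $F\in\{G,H\}$. The constants below do not depend on $m$ or $\lambda$.*

*(a) $G\ge0$ on $\mathbb R$, $G\ge1/6$ on $[0,1]$, and $G\ge e^{-R^2/4}$ on $[-R,0]$.*

*(b) For real $z\ge-R$, $\ |F(z)|\le C_R(1+|z|)^{-3}e^{-z^2/(8m^3)}$.*

*(c) The function $F^\sharp(z)=\mathbb E\,F(z+i\lambda\zeta)$ is real on $\mathbb R$. For real $z$,*
$$|F^\sharp(z)|\le e^{Cm}e^{-z^2/(6m^3)},\qquad\mathbb E\,F^\sharp(z+\lambda\zeta)=F(z).$$

*Proof.* Let $q(z)=(\sin\sqrt z/\sqrt z)^8$. For $z<0$, $q(z)=(\sinh\sqrt{|z|}/\sqrt{|z|})^8\ge1$. On $[0,1]$, $q\ge\sin^81$. This gives (a).

For $z\ge1$, we have $q(z)\le z^{-4}$ and $|zq'(z)|\le Cz^{-7/2}$. Since
$$H=\Big(q+zq'-\frac{z^2}{2m^3}q\Big)e^{-z^2/(4m^3)},$$
(b) follows.

For (c), use $|q(z)|\le e^{8\sqrt{|z|}}$ on $\mathbb C$, and Young's inequality in the form $8\sqrt{|x|}\le Cm+x^2/(32m^3)$. They give
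$$|G(x+iy)|\le e^{Cm}\exp\Big(\frac{9y^2-7x^2}{32m^3}\Big).$$
Cauchy's estimate on unit circles then gives, for both $G$ and $H$,
$$|F(x+iy)|\le e^{Cm}\exp\Big(\frac{2y^2-x^2}{6m^3}\Big).$$
As $\mathbb E\,e^{\zeta^2/3}<\infty$, the bound on $F^\sharp$ follows. The function $F^\sharp$ is real because $F(\bar z)=\overline{F(z)}$.

Finally, let $\zeta'$ be an independent copy of $\zeta$. The variable $\zeta+i\zeta'$ is rotation invariant, and $F(z+\lambda(\zeta+i\zeta'))$ is integrable by the last display. By the mean value property, its expectation is $F(z)$. ∎

## Appendix C. Proof of the minimax lower bound

We push the boundary of a flat domain inwards, and put the removed mass back so that many moments are unchanged.

### C.1 Moment matching

**Lemma C.1.** *Let $m\ge1$ be an integer, $0<w\le1$, $\ell=w/m^2$ and $0<\varepsilon\le\ell$. For $a\in[0,\varepsilon]$ there is a Lipschitz function $k_a$ on $\mathbb R$, supported in $[\varepsilon,\varepsilon+w]$ and with $k_0=0$, such that*
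$$\mu_a=k_a-\mathbf 1_{[0,a)}$$
*is orthogonal to all polynomials of degree less than $m$. Moreover,*
$$|k_a|\le C\varepsilon/\ell,\qquad|\partial_tk_a|\le C\varepsilon/\ell^2,\qquad|\partial_ak_a|\le C/\ell .$$

*Proof.* Let $\mathsf L_i$ be the Legendre polynomials of $[0,1]$. They satisfy $|\mathsf L_i|\le1$ on $[0,1]$, $\mathsf L_i(1)=1$ and $\mathsf L_i(0)=(-1)^i$. For $z\in[-m^{-2},0]$ and $i<m$, Laplace's integral formula gives $|\mathsf L_i(z)|\le(1+C/m)^m\le C$. Put
$$q_z=\sum_{i<m}(2i+1)\mathsf L_i(z)\mathsf L_i-\lambda\mathsf L_m-\lambda'\mathsf L_{m+1},$$
with $\lambda,\lambda'$ chosen so that $q_z(0)=q_z(1)=0$. The sum is $O(m^2)$ on $[0,1]$. Since $m$ and $m+1$ have opposite parities, $\lambda$ and $\lambda'$ exist and are also $O(m^2)$.

Thus $|q_z|\le Cm^2$ on $[0,1]$, and $|q_z'|\le Cm^4$ by Markov's inequality. By orthogonality, $\int_0^1q_z\rho=\rho(z)$ for every polynomial $\rho$ of degree less than $m$. The function
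$$k_a(t)=\mathbf 1_{[\varepsilon,\varepsilon+w]}(t)\,\frac1w\int_0^aq_{(t'-\varepsilon)/w}\Big(\frac{t-\varepsilon}w\Big)\,dt'$$
has all the required properties. ∎

### C.2 Construction of hypotheses

Use coordinates $(t,v)\in\mathbb R\times\mathbb R^{d-1}$ on $\mathbb R^d\subset\mathbb R^D$. Fix a smooth convex body $M_0\subset\mathbb R^d$ that coincides with $\{t\ge0\}$ in $[-3,3]^d$ and whose boundary has reach at least $4$. A dilated smooth convex body with a flat face will do. Let $P_0$ be uniform on $M_0$, with density $f_0$. We assume $f_{\min}\le f_0/2$ and $f_{\max}\ge2f_0$.

Let $0\le\phi\le1$ be a smooth function on $\mathbb R^{d-1}$, supported in the unit ball and equal to $1$ on $\mathrm B(0,1/2)$. Let $h=K\sqrt\varepsilon$, with $K\ge1$ a large constant and $\varepsilon$ small. Choose $2h$-separated points $v_1,\dots,v_J$ in $[-1,1]^{d-1}$, with $J\ge h^{1-d}$. Put $a_j(v)=\varepsilon\phi((v-v_j)/h)$, and let $P_j$ have density
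$$f_0\big(\mathbf 1_{M_0}(t,v)+\mu_{a_j(v)}(t)\big).$$
Its total mass is $1$ by Lemma C.1. We always impose
$$\varepsilon\le c_*\ell^{1+\beta}\tag{C.1}$$
for a small constant $c_*$. The support of $P_j$ is then $M_j=M_0\setminus\{0\le t<a_j(v)\}$.

*Reach.* The set $M_j$ is the image of $M_0$ under $\Psi(t,v)=(t+a_j(v)\chi(t),v)$, where $\chi$ is a fixed smooth function supported in $[-1,1]$ with $\chi(0)=1$. For $K$ large and $\varepsilon$ small, $\Psi$ and $\Psi^{-1}$ are $1.1$-Lipschitz, and $d\Psi$ is $\frac14$-Lipschitz. By [13, Theorem 4.19], such a map sends sets of reach at least $4$ to sets of reach at least $4/((1.1+1)\,1.1^2)>1$. Hence $M_j\in\mathcal M^{d,D}$.

*Density.* On $M_j$ the density is $f_0(1+k_{a_j(v)}(t))$. The perturbation is bounded by $C\varepsilon/\ell\le Cc_*$, and has Lipschitz constant $C(\varepsilon/\ell)(\ell^{-1}+h^{-1})$. Its $\beta$-Hölder constant is therefore at most
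$$C(\varepsilon/\ell)(\ell^{-\beta}+h^{-\beta})\le Cc_*+C\varepsilon^{1-\beta/2}/\ell\le C\sqrt{c_*}.$$
The last step uses (C.1) and $(1+\beta)(1-\beta/2)\ge1$. So $P_j\in\mathcal P_\beta$ for small $c_*$.

*Separation.* For $i\ne j$, the point $(0,v_j)$ lies on $\partial M_i$ and is at distance $\varepsilon$ from $M_j$. The $M_j$ are thus $\varepsilon$-separated in Hausdorff distance, and so are their boundaries.

### C.3 Divergences

Let $\mathrm{KL}_j$ be the Kullback–Leibler divergence of the law of the $n$ observations under $P_j$ from their law under $P_0$. Revealing $v$ without noise can only increase it, and the last $D-d$ coordinates carry no information. Bounding it by the $\chi^2$ divergence gives
$$\mathrm{KL}_j\le Cnh^{d-1}\sup_aI(\mu_a),\qquad I(\mu)=\int\frac{(\mu*\varphi_\sigma)^2}{\mathbf 1_{[0,3]}*\varphi_\sigma},$$
where $\varphi_\sigma$ is now the law $\mathcal N(0,\sigma^2)$.

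We use two bounds on $I$, for $\mu$ supported in $[0,3]$. By Cauchy–Schwarz,
$$I(\mu)\le\int\mu^2.\tag{C.2}$$
For $0<\sigma\le1$, Jensen's inequality gives $\mathbf 1_{[0,\sigma]}*\varphi_\sigma\ge e^{-1/24}\sigma\,\varphi_\sigma(\cdot-\sigma/2)$. Also
$$\int\frac{\varphi_\sigma(t-y)\varphi_\sigma(t-y')}{\varphi_\sigma(t-t_0)}\,dt=e^{(y-t_0)(y'-t_0)/\sigma^2}.$$
Expanding this exponential with $t_0=\sigma/2$, we get
$$I(\mu)\le\frac C\sigma\sum_{i\ge0}\frac1{i!\,\sigma^{2i}}\Big(\int(y-\sigma/2)^i\mu(y)\,dy\Big)^2.\tag{C.3}$$

By Fano's inequality [21, Chapter 2], both minimax risks are at least $\varepsilon/4$ as soon as
$$J\ge16,\qquad\max_j\mathrm{KL}_j\le\tfrac14\log J.\tag{C.4}$$
In each case below, $\varepsilon\to0$ uniformly as $n\to\infty$, so $J\ge16$ for $n\ge n_0$. Since $d\ge2$, we have $\log J\ge c\log n$ whenever $\varepsilon$ is at most a fixed negative power of $n$. We treat the three terms of (1.1) in turn.

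*First term.* Take $m=w=1$ and $\varepsilon=c'(\log n/n)^{2/(d+1)}$. By (C.2), $I(\mu_a)\le C\varepsilon$. So $\mathrm{KL}_j\le Cn\varepsilon^{(d+1)/2}$, and (C.4) holds for small $c'$.

*Second term.* We may assume $\sigma\ge(\log n/n)^{2/(d+1)}$, since otherwise the first term is larger. Take $m=w=1$ and $\varepsilon=c'(\sigma\log n/n)^{2/(d+3)}$, which is at most $\sigma$. Apply (C.2) to $k_a$ and (C.3) to $\mathbf 1_{[0,a)}$. This gives $I(\mu_a)\le C\varepsilon^2/\sigma$. So $\mathrm{KL}_j\le Cn\varepsilon^{(d+3)/2}/\sigma$, and (C.4) holds for small $c'$.

*Third term.* Let $\sigma>0$, and take
$$m=\lceil K'L\rceil,\qquad w=\sigma\sqrt m/10,\qquad\varepsilon=c_*\ell^{1+\beta},$$
with $K'\ge100$ a constant. Since $\sigma\le1/\log n$ and $L=O(\log n)$, we have $w\le1$ for large $n$. Also $\ell=\sigma m^{-3/2}/10$, so $\varepsilon\asymp(\sigma/L^{3/2})^{1+\beta}$.

On the support of $\mu_a$ we have $|y-\sigma/2|\le2w=\sigma\sqrt m/5$. Moreover $\int|\mu_a|\le C\varepsilon m^2$, and the terms $i<m$ in (C.3) vanish. Using $i!\ge(i/e)^i$,
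$$I(\mu_a)\le\frac{C\varepsilon^2m^4}\sigma\sum_{i\ge m}\frac{(m/25)^i}{i!}\le\frac{C\varepsilon^2m^4}\sigma\Big(\frac e{25}\Big)^m\le\frac{C\varepsilon^2}\sigma e^{-m}.$$
As $\varepsilon\le\sigma^{1+\beta}$ and $n\sigma^\gamma\le e^L\log n$, it follows that
$$\mathrm{KL}_j\le Cn\sigma^\gamma e^{-m}\le Ce^{-(K'-1)L}\log n,$$
where $C$ does not depend on $K'$.

If $\sigma^\gamma\le n^{-1/2}$, then $\log J\ge c\log n$, and (C.4) holds for large $K'$ because $L\ge1$. Otherwise $L\ge\frac13\log n$ for large $n$, so $\mathrm{KL}_j\le1/n$ and (C.4) holds again.

Each of the three terms of $\varepsilon_n$ is thus a lower bound up to a constant, which proves Theorem 3.3. ∎
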